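\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\FF{\mathbb{F}}
\def\eps{\varepsilon}
\def\cB{\mathcal{B}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\val}{val}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\begin{document}

\title{Asymptotically Perfect Bases for Sums and Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the cyclic group of order $N$ is the sum set of a set of size $(\sqrt2+o(1))\sqrt N$, and the difference set of a set of size $(1+o(1))\sqrt N$. Both sizes match the counting bound, and the first set can be chosen to have more sums than differences. We also show that the smallest additive bases, difference bases and sparse rulers for $\{0,\dots,n\}$ are given asymptotically by their continuous relaxations. In particular, each needs at most $(1+o(1))\sqrt{8n/\pi}$ elements. This improves the known bounds in all three problems and disproves the conjecture that Wichmann's rulers are optimal.
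\end{abstract}

\section{Introduction}\label{sec:intro}

For a finite subset $A$ of an abelian group, write
\[
A+A=\{a+b:a,b\in A\},\qquad A-A=\{a-b:a,b\in A\}.
\]
A set of size $k$ has at most $k(k+1)/2$ sums and at most $k^2-k+1$ differences. Because of this factor of two, sets with more sums than differences (MSTD sets) are regarded as exceptional. Zhao \cite{Zhao} counted them in finite abelian groups. His proof shows that almost every MSTD subset of $\ZZ_N=\ZZ/N\ZZ$ satisfies
\begin{equation}\label{eq:mstd}
A+A=\ZZ_N,\qquad A-A\neq\ZZ_N .
\end{equation}
He asked for constructions of MSTD sets in cyclic groups, and proposed studying sets with about $\sqrt N$ elements.

At that size one meets a more basic question: can the sums, or the differences, fill the group as soon as there are enough of them? For differences, Singer \cite{Singer} showed that they can when $N=q^2+q+1$ and $q$ is a prime power. For all large $N$, Banakh and Gavrylkiv \cite{BG} obtained size $\frac{2}{\sqrt3}\sqrt N$. For sums, Jia and Shen \cite{JS} obtained size $(\sqrt3+o(1))\sqrt N$. Whether $\sqrt2$ can be reached, even for infinitely many $N$, is Problem 33 in Green's list \cite{Green}. Our first result settles both questions.

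\begin{theorem}\label{thm:cyclic}
As $N\to\infty$ through all integers,
\begin{align*}
\min\{\abs A:A+A=\ZZ_N\}&\sim\sqrt{2N},\\
\min\{\abs A:A-A=\ZZ_N\}&\sim\sqrt{N}.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor:mstd}
The smallest set satisfying \eqref{eq:mstd} has $(\sqrt2+o(1))\sqrt N$ elements.
\end{corollary}

The same method applies to three classical problems about the integers. Let $k_+(n)$ and $k_-(n)$ be the least size of a set $A\subset\{0,\dots,n\}$ such that $A+A$, respectively $A-A$, contains $\{0,\dots,n\}$. Such sets are called \emph{additive bases} and \emph{sparse rulers}. Define $k_-^*(n)$ like $k_-(n)$, but allow any $A\subset\ZZ$; these sets are the \emph{difference bases}.

For an integrable function $f\ge0$, put
\[
f_+(s)=\int f(x)f(s-x)\,dx,\qquad f_-(s)=\int f(x)f(x-s)\,dx .
\]
Let $\sigma_\pm$ be the infimum of $\int f$ over all such $f$ that are supported in $[0,1]$ and satisfy $f_\pm\ge1$ almost everywhere on $[0,1]$. Define $\sigma_-^*$ like $\sigma_-$, with no restriction on the support.

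\begin{theorem}\label{thm:interval}
As $n\to\infty$,
\[
k_+(n)\sim\sigma_+\sqrt{2n},\qquad k_-(n)\sim\sigma_-\sqrt n,\qquad k_-^*(n)\sim\sigma_-^*\sqrt n .
\]
\end{theorem}

The identity $\int_0^s(\pi x)^{-1/2}(\pi(s-x))^{-1/2}\,dx=1$ shows that $f(x)=(\pi x)^{-1/2}$ on $[0,1]$ is admissible for $\sigma_+$. It also shows that $f(x)=(\pi\min\{x,1-x\})^{-1/2}$ is admissible for $\sigma_-$ and $\sigma_-^*$. The integrals of these functions are $2/\sqrt\pi$ and $\sqrt{8/\pi}$, which gives the following.

\begin{corollary}\label{cor:pi}
Each of $k_+(n)^2/n$, $k_-(n)^2/n$ and $k_-^*(n)^2/n$ converges to a limit that is at most $8/\pi=2.546\dots$.
\end{corollary}

Here are the best earlier asymptotic bounds on these three ratios that we know of.
\begin{center}
\begin{tabular}{lll}
 & lower bound & upper bound\\ \hline
additive bases & $2.181$ (Yu \cite{Yu}) & $3.459$ (Kohonen \cite{Kohonen})\\
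sparse rulers & $2.434$ (Leech \cite{Leech}) & $3$ (Wichmann \cite{Wichmann})\\
difference bases & $2.434$ (Leech \cite{Leech}) & $2.639$ (Georgiev et al.\ \cite{GGTW})
\end{tabular}
\end{center}
The study of $k_+$ goes back to Rohrbach \cite{Rohrbach}, and to our knowledge even the existence of the limit was open in that case. The difference problems go back to R\'edei and R\'enyi \cite{RR} and to Erd\H os and G\'al \cite{EG}. Wichmann's rulers have been conjectured to be optimal for large $n$, and Corollary~\ref{cor:pi} shows that they are not.

Continuous relaxations were known to govern problems of this kind when the number of representations is large. Cilleruelo, Ruzsa and Vinuesa \cite{CRV} proved this for generalized Sidon sets. Kravitz \cite{Kravitz} proved it for sets representing each difference at least $g$ times, in the limit $g\to\infty$; the constant there is $\sigma_-^*$, which comes from an inequality of Barnard and Steinerberger \cite{BS}. The point of Theorem~\ref{thm:interval} is that one representation costs no more, proportionally, than many.

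Section~\ref{sec:profile} explains the strategy and states a covering result behind both theorems. Section~\ref{sec:matchings} builds a set whose representations form induced matchings, and Section~\ref{sec:lifting} turns that set into an efficient cover. Section~\ref{sec:bounding} deduces the results above, and Section~\ref{sec:discussion} lists some open problems.

\section{Covering with a given profile}\label{sec:profile}

We treat sums and differences together. Fix a sign $\pm$, and put $\kappa=2$ for the plus sign and $\kappa=1$ for the minus sign. Let $\TT=\RR/\ZZ$, and define $f_\pm$ on $\TT$ by the same formulas as on $\RR$. A \emph{step function} on $\TT^D$ is a finite linear combination of indicators of boxes. The measure of a set $I$ in a torus is written $\abs I$.

Let us first describe the idea. In a random set of size about $\sqrt{\kappa pJ}$ in $\ZZ_J$, with $p$ large, most elements have about $p$ representations. This cover is even, but it wastes a factor of $p$. To recover the factor, we enlarge the group and give each target a spare coordinate in $\FF_p$, whose $p$ values are shared out among its $p$ representations. Every element that takes part must keep this coordinate fixed. That spoils the pairs formed by elements of two \emph{different} representations of the target. So we need a set in which only a small proportion of all pairs arise in this way. In graph language, the representations of each target should be an induced matching in a nearly complete graph.

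Nearly complete graphs that split into large induced matchings were found by Alon, Moitra and Sudakov \cite{AMS}, in the line of work begun by Ruzsa and Szemer\'edi \cite{RS}. Here the matchings must also be fibers of the sum map, and must be spread evenly over the whole group. We achieve this with a weighted elliptic quadric. The outcome is the following statement.

\begin{proposition}\label{prop:main}
Let $f\ge0$ be a step function on $\TT$, and let $I$ be a finite union of arcs on which $f_\pm\ge1$. For the minus sign, assume that $I\subset[0,1/2]$. For every $\eps>0$ there are positive integers $\xi$ and $K$ such that, for all large $N$, some $A\subset\ZZ_N$ has these properties.
\begin{enumerate}
\item[(a)] $\abs A\le(\int f+\eps)\sqrt{\kappa N}$.
\item[(b)] For every $a\in A$, the point $\xi a/N$ is within $\eps$ of the support of $f$.
\item[(c)] The $y\in\ZZ_N$ with $\xi y/N\in I$ and $y\notin A\pm A$ lie in $K$ intervals that have at most $\eps N$ elements in total.
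\end{enumerate}
\end{proposition}

The exceptions in (c) are cheap to repair.

\begin{lemma}\label{lem:patch}
Let $S$ be a union of $K$ arithmetic progressions in $\ZZ$ or $\ZZ_N$, all with common difference $\xi$, and with $m$ terms in total. For every integer $k\ge1$ there is a set $T\subset S\cup\{0,\xi,\dots,(k-1)\xi\}$ with $S\subset T\pm T$ and $\abs T\le k+m/k+K$.
\end{lemma}

\begin{proof}
Cut the progressions into at most $m/k+K$ runs of at most $k$ consecutive terms. Let $T$ consist of $0,\xi,\dots,(k-1)\xi$ and one term from each run: the first term for the plus sign, and the last term for the minus sign.
\end{proof}

\section{Induced matchings}\label{sec:matchings}

\subsection{A distribution with flat sums}

The zero set of an elliptic quadratic form in four variables has only two nontrivial Fourier coefficients; it is a standard example of a two-weight set \cite{CK}. Adding a suitable mass at the origin makes the two coefficients equal in absolute value. This gives the next lemma, which is proved in the Appendix.

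\begin{lemma}\label{lem:quadric}
Let $q\ge5$ be prime and $\omega=1/(2q-1)$. There is a probability distribution $\nu$ on $\FF_q^4$, supported on at most $q^3$ points, such that $\nu(-v)=\nu(v)$ for all $v$,
\[
\frac1{4q}\le\nu(0)\le\frac19,\qquad\text{and}\qquad (\nu*\nu)(v)=(1-\omega^2)q^{-4}\quad\text{for all }v\ne0 .
\]
\end{lemma}

Two independent samples from $\nu$ cancel with probability $O(q^{-2})$. On the other hand, two representations of the same sum both use the origin with probability of order $q^{-1}$. We now amplify this gap.

\subsection{Linked pairs}

\begin{lemma}\label{lem:linked}
For every $\eta>0$ there are an integer $D$, a step function $\psi\ge0$ on $\TT^D$ with integral $1$, and a symmetric relation on $\TT^D$, called being \emph{linked}, whose indicator is a step function, such that the following holds. For $s,x,x'\in\TT^D$, put $y=\pm(s-x)$ and $y'=\pm(s-x')$. Let $w(x,s)=0$ if $x$ and $y$ are linked, and $w(x,s)=\psi(x)\psi(y)$ otherwise. Then:
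\begin{enumerate}
\item[(a)] The function $H(s)=\int w(x,s)\,dx$ is continuous, $H\le1$, and $\int H\ge1-\eta$.
\item[(b)] The integral of $w(x,s)w(x',s)$, over all $(s,x,x')$ for which one of $x,y$ is not linked to one of $x',y'$, is at most $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work on $\TT^4$. Take $q$ and $\nu$ from Lemma~\ref{lem:quadric}. Divide $\TT^4$ into cubes of side $1/q$ centered at the points $v/q$, and let $[x]\in\FF_q^4$ be the index of the cube containing $x$. Use the density $q^4\nu([x])$, and call $x,y$ linked if $[x]\pm[y]=0$. In particular, $x$ and $y$ are linked whenever $[x]=[y]=0$.

Let $\Lambda_v$ be the density of $(v+U+U')/q$, where $U,U'$ are independent and uniform on $[-1/2,1/2]^4$. It is continuous, its support has measure $16q^{-4}$, and $q^{-4}\sum_v\Lambda_v=1$. Since $\nu$ is symmetric, for either sign the function in (a) is
\[
h=(1-\omega^2)q^{-4}\sum_{v\ne0}\Lambda_v .
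\]
Hence $h\le1$ and $\int h=(1-\omega^2)(1-q^{-4})\ge1-q^{-2}$. The contribution to $h$ from pairs with $[x]=0$ is
\[
h_0=\nu(0)\sum_{v\ne0}\nu(v)\Lambda_v ,
\]
and the contribution from pairs with $[y]=0$ is the same function. We have $\int h_0=\nu(0)(1-\nu(0))\ge1/(5q)$, and the support of $h_0$ has measure at most $16/q$. By the Cauchy--Schwarz inequality,
\[
\int h_0^2\ge\frac1{400q}.
\]

Now let $k=\lceil q^{3/2}\rceil$ and $D=4k$. Let $\psi$ be the product of $k$ copies of the density above, and call two points of $(\TT^4)^k$ linked if they are linked in at least one factor. Then $w$ and $H$ are products over the factors. So $H\le1$ and $\int H\ge1-kq^{-2}$.

For (b), choose one of $x,y$ and one of $x',y'$. If the two chosen points are not linked, then there is no factor in which both have index $0$. The integral over this event is therefore at most
\[
\Big(\int(h^2-h_0^2)\Big)^k\le\Big(1-\frac1{400q}\Big)^k\le e^{-\sqrt q/400}.
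\]
There are four choices, so (a) and (b) both hold when $q$ is large.
\end{proof}

\subsection{A random choice}

We will use colors $1,\dots,r$. Let $\cP$ be the set of pairs of colors $(c,c')$ with $c<c'$ for the plus sign, and with $c\ne c'$ for the minus sign. Thus $\abs\cP=r(r-1)/\kappa$. Given sets $X_1,\dots,X_r\subset\ZZ_J$, a \emph{vertex} is a pair $(x,c)$ with $x\in X_c$. The \emph{value} of an ordered pair of vertices $((x,c),(y,c'))$ is $x\pm y$.

When $R$ divides $J$, we split $\ZZ_J$ into $J/R$ \emph{blocks} of $R$ consecutive residues. The block $\{g,\dots,g+R-1\}$ is \emph{eligible} if the arc $[g/J,(g+R-1)/J]$ lies in the interior of $I$.

\begin{lemma}\label{lem:matchings}
Let $f,I,\eps$ be as in Proposition~\ref{prop:main}, and let $r\ge2$ and $R\ge1$. For every large integer $t$ there are a multiple $J$ of $R$, sets $X_1,\dots,X_r\subset\ZZ_J$, a family $\cB$ of eligible blocks, and a set $M_B$ of ordered pairs of vertices for each $B\in\cB$, with these properties.
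\begin{enumerate}
\item[(a)] $\sum_c\abs{X_c}\le r(\int f+\eps)\sqrt{tJ}$, and $f(x/J)>0$ for every vertex $(x,c)$.
\item[(b)] $R\abs\cB\ge(\abs I-\eps)J$.
\item[(c)] For each $g\in B$ and $(c,c')\in\cP$, the set $M_B$ contains exactly $t$ pairs with value $g$ and colors $(c,c')$. It contains no other pairs, and its pairs are vertex-disjoint.
\item[(d)] If $B\ne B'$, then no pair in $M_B$ has both of its vertices covered by $M_{B'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$ with $2\delta\int f<\eps$. We choose $t$ large, then $\eta$ small, and take $D$ and $\psi$ from Lemma~\ref{lem:linked}. Finally let $L\to\infty$, which is what $o(1)$ refers to below. Put
\[
J=RL^{D+1},\qquad \theta(x)=(Lx/J,\dots,L^Dx/J)\in\TT^D\quad(x\in\ZZ_J).
\]
Then $\theta$ is a homomorphism and $\theta(1)\to0$. For a fixed nonzero integer vector $(k_0,\dots,k_D)$, the number $\sum k_iL^i$ is not divisible by $J$ once $L$ is large. By Weyl's criterion, the points $(x/J,\theta(x))$ become equidistributed in $\TT^{D+1}$, uniformly over all boxes.

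Put $x$ into $X_c$ with probability
\[
\rho\, f(x/J)\,\psi(\theta(x)),\qquad\text{where }\rho=(1+\delta)\sqrt{t/J},
\]
independently for all $x$ and $c$. The expected number of vertices is $r\rho J(\int f+o(1))$, so (a) holds with probability $1-o(1)$.

Call two vertices linked if their images under $\theta$ are linked. A \emph{candidate} is an ordered pair of unlinked vertices whose colors lie in $\cP$ and whose value lies in an eligible block. Two distinct candidates have different vertex sets. For the plus sign this follows from the ordering of the colors. For the minus sign it holds because $g/J$ and $-g/J$ cannot both lie in $(0,1/2)$.

Two distinct candidates \emph{clash} if their values lie in the same block and some vertex of one is not linked to some vertex of the other. Note that candidates in the same block that share a vertex always clash. Call an eligible block \emph{bad} if it contains a clash, or if some $g$ in it has fewer than $t$ candidates with some pair of colors in $\cP$. We bound the expected number of bad blocks.

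\emph{Too few candidates.} Fix $g$ in an eligible block and $(c,c')\in\cP$. Since $c\ne c'$, the number of candidates with this value and these colors is a sum of independent indicators. By equidistribution its mean is
\[
(1+\delta)^2\,t\,\big(f_\pm(g/J)H(\theta(g))+o(1)\big),
\]
uniformly in $g$. By Lemma~\ref{lem:linked}(a), we have $H(\theta(g))\ge1-\delta/4$ for all but at most $(4\eta/\delta+o(1))J$ residues $g$. When this inequality holds, the mean is at least $(1+\delta)t$. Chebyshev's inequality then bounds the probability of having fewer than $t$ candidates by $2/(\delta^2t)$.

\emph{Clashes.} There are $O(J^2)$ possible clashes on three vertices, and each occurs with probability $O(J^{-3/2})$. They contribute $o(J)$ to the expected number of clashes.

For clashes on four vertices, fix the colors and the difference $e$ between the two values, where $\abs e<R$. Let the values be $g$ and $g+e$, and let the first vertices be at $x$ and $x'$. As $(g,x,x')$ runs over $\ZZ_J^3$, its image under $\theta$ becomes equidistributed. Since $\theta(e)\to0$, replacing $g+e$ by $g$ affects the values of $\psi$ and the linking relation for only $o(J^3)$ triples. So Lemma~\ref{lem:linked}(b) bounds the expected number of these clashes by $\rho^4J^3\|f\|_\infty^4(\eta+o(1))$. There are at most $2Rr^4$ choices of the colors and of $e$.

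Altogether, the expected number of bad blocks, divided by $J/R$, is at most
\[
\frac{2Rr^2}{\delta^2t}+\frac{4R\eta}{\delta}+32R^2r^4t^2\|f\|_\infty^4\,\eta+o(1).
\]
This is less than $\eps/4$ by the order in which we chose the parameters. Hence there is an outcome in which (a) holds and at most $\eps J/(2R)$ blocks are bad. Let $\cB$ consist of the eligible blocks that are not bad. The eligible blocks have total size $(\abs I-o(1))J$, so (b) holds. Form $M_B$ by keeping $t$ candidates for each value in $B$ and each pair of colors. This gives (c).

For (d), suppose that both vertices of a pair in $M_B$ are covered by $M_{B'}$. These two vertices are unlinked, whereas vertices from different pairs of $M_{B'}$ are linked. So they are the vertices of a single pair of $M_{B'}$. A candidate is determined by its vertex set, and therefore $B=B'$.
\end{proof}

\section{Lifting}\label{sec:lifting}

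\subsection{Separating the representations}

We now replace each vertex by an affine subspace. Giving different slopes to different colors is a familiar device in the construction of covering codes; see \cite{CHLL}. The extra feature here is that a vertex has slope zero in the coordinates belonging to the matchings that cover it.

Let $p>r^2$ be a prime, and suppose that $t=\lceil p/\abs\cP\rceil$ in Lemma~\ref{lem:matchings}. Partition $\FF_p$ into nonempty intervals $S_{c,c'}$, one for each $(c,c')\in\cP$, of size at most $t$. Let
\[
G=\ZZ_J\times\FF_p^{\cB}\times\FF_p^{\cB}\times\FF_p ,
\]
and write its elements as $(g,y,h,z)$.

\begin{lemma}\label{lem:lift}
There are sets $A_1,\dots,A_r\subset G$ with $\abs{A_c}\le p^{\abs\cB}\abs{X_c}$, such that the first coordinate of each element of $A_c$ lies in $X_c$, and
\[
A_c\pm A_{c'}\supset\{(g,y,h,z):g\in B,\ h_B\in S_{c,c'}\}
\]
for all $B\in\cB$ and $(c,c')\in\cP$.
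\end{lemma}

\begin{proof}
For each $g\in B$ and $(c,c')\in\cP$, label the $t$ corresponding pairs of $M_B$ with elements of $S_{c,c'}$, using every label at least once. If $(v,v')\in M_B$ has label $i$, put $\ell_B(v)=i$ and $\ell_B(v')=0$. This is well defined because the pairs of $M_B$ are vertex-disjoint. For a vertex $v=(x,c)$ and $u\in\FF_p^{\cB}$, define
\[
a(v,u)=\Big(x,\ u,\ (h_B)_{B\in\cB},\ c\sum_{B\in\cB}u_B\Big),\qquad
h_B=\begin{cases}\ell_B(v)&\text{if $M_B$ covers $v$},\\ cu_B&\text{otherwise.}\end{cases}
\]
Let $A_c$ be the set of all $a(v,u)$ with $v$ of color $c$.

Consider a target $(g,y,h,z)$ with $g\in B$ and $h_B\in S_{c,c'}$. Choose $(v,v')\in M_B$ with value $g$, colors $(c,c')$ and label $h_B$. For all $u$ and $u'$, the element $a(v,u)\pm a(v',u')$ agrees with the target in the coordinates $g$ and $h_B$.

For $B'\ne B$, agreement in $y_{B'}$ and $h_{B'}$ amounts to prescribing
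\[
u_{B'}\pm u'_{B'}\qquad\text{and}\qquad \alpha u_{B'}\pm\alpha'u'_{B'} .
\]
By Lemma~\ref{lem:matchings}(d), the pair $(\alpha,\alpha')$ is $(c,c')$, $(0,c')$ or $(c,0)$. In each case $\alpha\ne\alpha'$ in $\FF_p$, so there is a solution. Once these variables are fixed, agreement in $y_B$ and $z$ amounts to prescribing $u_B\pm u'_B$ and $cu_B\pm c'u'_B$. This is possible because $c\ne c'$.
\end{proof}

\subsection{Pairwise complementary sets of integers}

The group $G$ is far from cyclic, and passing to a cyclic group creates carries. To control them we need an analogue in $\ZZ$ of lines with distinct slopes. As slopes we use algebraic integers whose differences are units, as in Lenstra's work on Euclidean number fields \cite{Lenstra}.

\begin{lemma}\label{lem:spread}
For every $r$ there is $b\ge1$ with the following property. For every large real $W$ there are sets $F_1,\dots,F_r\subset\ZZ\cap[-bW,bW]$, each of size at most $(1+o(1))\sqrt W$, such that, for all $c\ne c'$ and all $x\in\RR$, there is an integer $j$ for which every integer within distance $2$ of $x-jW$ lies in $F_c\pm F_{c'}$.
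\end{lemma}

\begin{proof}
Implied constants in this proof depend only on $r$. Let $\zeta$ be a root of unity of prime order greater than $r$, and put $\lambda_c=1+\zeta+\dots+\zeta^{c-1}$. For $c\ne c'$, the difference $\lambda_c-\lambda_{c'}$ is a unit in $\ZZ[\zeta]$. Fix a basis of $\ZZ[\zeta]$, and so identify $\ZZ[\zeta]^2$ with $\ZZ^d$. Then
\[
P(u,v)=(u\pm v,\ \lambda_cu\pm\lambda_{c'}v)
\]
is an automorphism of $\ZZ^d$. For a large integer $U$, let $\val(z)=\sum_{i=1}^dz_iU^{i-1}$ and
\[
F_c(U)=\{\val(u,\lambda_cu):\|u\|_\infty\le U/2+U^{2/3}\}.
\]
This set has at most $(1+o(1))U^{d/2}$ elements, all of size $O(U^d)$. We claim that for every integer $n$ there is an integer $j$ such that
\begin{equation}\label{eq:robust}
n-jU^d+e\in F_c(U)\pm F_{c'}(U)\qquad\text{for all integers $e$ with }\abs e\le\sqrt U .
\end{equation}

Choose $z\in\{0,\dots,U-1\}^d$ with $\val(z)\equiv n\pmod{U^d}$. Write $P^{-1}z=w+Uk$, where $w,k\in\ZZ^d$, $\|w\|_\infty\le U/2$ and $\|k\|_\infty=O(1)$. Multiplication by $U$ shifts digits by one place. Hence $\val(UPk)\equiv\val(z')\pmod{U^d}$ for some $z'$ with $\|z'\|_\infty=O(1)$, and so $\val(Pw+z')=n-jU^d$ for some $j$. The vector
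\[
(u,v)=w+P^{-1}\big(z'+(e,0,\dots,0)\big)
\]
has norm at most $U/2+O(\sqrt U)$ and satisfies $\val(P(u,v))=n-jU^d+e$. This proves \eqref{eq:robust}.

Given $W$, let $U=\lfloor\log W\rfloor$ and $V=\lfloor W^{1/d}/U\rfloor$. For large $W$ we have $0\le W-(UV)^d\le V^d$. Define
\[
F_c=\{V^da+a':a\in F_c(U),\ a'\in F_c(V)\}.
\]
These sets have the required size and range. For the covering property we may assume that $0\le x<W$. Apply \eqref{eq:robust} to $n=\lfloor x/V^d\rfloor$. Since $n=O(U^d)$, the resulting $j$ is $O(1)$.

Let $y$ be an integer within distance $2$ of $x-jW$. By \eqref{eq:robust} with $V$ in place of $U$, there is $j'$ with $y-j'V^d\in F_c(V)\pm F_{c'}(V)$. Then
\[
j'=y/V^d+O(1)=n-jU^d+O(1).
\]
So $j'\in F_c(U)\pm F_{c'}(U)$, and hence $y\in F_c\pm F_{c'}$.
\end{proof}

\subsection{Changing the moduli}

We view a group $\prod_{i=1}^k\ZZ_{Q_i}$ inside $\TT^k$ through the map $a\mapsto(a_i/Q_i)_i$. Relative to the moduli $Q_i$, two points of $\TT^k$ are \emph{$\beta$-close} if their $i$th coordinates are within $\beta/Q_i$ of each other for every $i$.

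\begin{lemma}\label{lem:stretch}
Let $A_1,\dots,A_r\subset G=\prod_{i=1}^k\ZZ_{Q_i}$, let $b$ be as in Lemma~\ref{lem:spread}, and let $\eps>0$. If $N_1,\dots,N_k$ are all large enough, then there are sets $A'_1,\dots,A'_r\subset G'=\prod_i\ZZ_{N_i}$ with these properties, closeness being relative to the $Q_i$.
\begin{enumerate}
\item[(a)] $\abs{A'_c}\le(1+\eps)\abs{A_c}\sqrt{\abs{G'}/\abs G}$.
\item[(b)] Every point of $A'_c$ is $2b$-close to a point of $A_c$.
\item[(c)] Let $c\ne c'$ and $y\in G'$. If all points of $G$ that are $3b$-close to $y$ lie in $A_c\pm A_{c'}$, then $y\in A'_c\pm A'_{c'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:spread} with $W_i=N_i/Q_i$ to get sets $F_c^{(i)}$. The residue of $\lfloor aW_i\rfloor$ modulo $N_i$ depends only on the residue of $a$ modulo $Q_i$. So we may define
\[
A'_c=\big\{(\lfloor a_iW_i\rfloor+\phi_i)_i: a\in A_c,\ \phi_i\in F_c^{(i)}\big\}.
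\]
Parts (a) and (b) are immediate.

For (c), represent $y_i$ by an integer, and let $j_i$ be given by Lemma~\ref{lem:spread} for $x=y_i$. Then $\abs{y_i-j_iW_i}\le2bW_i+2\le3bW_i$. So $j=(j_i)_i\in G$ is $3b$-close to $y$, and $j=a\pm a'$ with $a\in A_c$ and $a'\in A_{c'}$. Modulo $N_i$, the number $\lfloor a_iW_i\rfloor\pm\lfloor a'_iW_i\rfloor$ is congruent to an integer within distance $2$ of $j_iW_i$. Subtracting that integer from $y_i$ leaves an element of $F_c^{(i)}\pm F_{c'}^{(i)}$, as required.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

It is enough to prove the proposition with $\eps$ replaced in the conclusion by a multiple of $\eps$ depending only on $f$. We may assume that $\eps<1$.

Choose $r$ with $r/(r-1)\le1+\eps$, and take $b$ from Lemma~\ref{lem:spread}. Choose an integer $R\ge9b/\eps$. Then choose a prime $p\ge9br^2/\eps$ so large that Lemma~\ref{lem:matchings} applies with $t=\lceil p/\abs\cP\rceil$. We have
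\[
r^2t\le\frac{r}{r-1}\kappa p+r^2\le(1+\eps)^2\kappa p .
\]
Since $\abs G=Jp^{2\abs\cB+1}$, the sets from Lemma~\ref{lem:lift} satisfy
\begin{equation}\label{eq:size}
\sum_c\abs{A_c}\le(1+\eps)\Big(\int f+\eps\Big)\sqrt{\kappa\abs G}.
\end{equation}

View $G$ inside $\TT^k$, where $k=2\abs\cB+2$, $Q_1=J$, and the other $Q_i$ equal $p$. For $B\in\cB$ and $(c,c')\in\cP$, define a box $\Omega_{B,c,c'}\subset\TT^k$ as follows. Its first coordinate ranges over the arc spanned by $B$, shortened by $4b/J$ at each end. Its $h_B$ coordinate ranges over the arc spanned by $S_{c,c'}$, shortened by $4b/p$ at each end. The other coordinates are unrestricted. By Lemma~\ref{lem:lift}, every point of $G$ that is $4b$-close to a point of this box lies in $A_c\pm A_{c'}$.

These boxes are disjoint. Every point of their union $\Omega$ has its first coordinate in $I$, and
\begin{equation}\label{eq:omega}
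\abs\Omega\ge\frac{\abs\cB(R-9b)}{J}\cdot\frac{p-9br^2}{p}\ge\abs I-3\eps .
\end{equation}

Apply Lemma~\ref{lem:stretch} with large, pairwise coprime moduli $N_i\ge3Q_i$. Then $A'_c\pm A'_{c'}$ contains every point of $G'$ that is $b$-close, relative to the $Q_i$, to a point of $\Omega_{B,c,c'}$. Let $N_0=\prod_iN_i$. The map $m\mapsto(m/N_i)_i$ identifies $\ZZ_{N_0}$ with $G'$. Apply Lemma~\ref{lem:stretch} again, now with a single coordinate, to pass from $\ZZ_{N_0}$ to $\ZZ_N$ for any large $N$. Let $A$ be the union of the $r$ resulting sets. Part (a) follows from \eqref{eq:size}.

Put $\xi_i=N_0/N_i$ and $\xi=\xi_1$. If $m/N_0$ is within $\beta/N_0$ of $y/N$, then $m/N_i$ is within $\beta/N_i$ of $\xi_iy/N$. So two applications of Lemma~\ref{lem:stretch}(b) show that, for $a\in A$, the point $\xi a/N$ is within $2b/N_1+2b/J\le\eps$ of the support of $f$. This is part (b).

Next take $\beta=3b$, and note that $3b/N_i\le b/Q_i$. Lemma~\ref{lem:stretch}(c) shows that $y\in A\pm A$ whenever $(\xi_iy/N)_i\in\Omega$. Thus each exception $y$ in part (c) has $y/N$ in the set
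\[
E=\{s\in\TT:\xi s\in I,\ (\xi_is)_i\notin\Omega\},
\]
which is a finite union of arcs that does not depend on $N$.

To estimate $\abs E$, write $s=(m+\tau)/N_0$ with $0\le\tau<1$. For fixed $\tau$, the point $(\xi_is)_i$ runs over a translate of the grid $G'$ as $m$ runs over $\ZZ_{N_0}$. Hence $\abs E\to\abs I-\abs\Omega$ as the $N_i$ tend to infinity. By \eqref{eq:omega} we may choose them so that $\abs E\le4\eps$. This gives part (c). \qed

\section{Bounding the size of bases}\label{sec:bounding}

\subsection{Cyclic groups}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
The lower bounds follow by counting pairs. For the upper bounds, apply Proposition~\ref{prop:main} with $f=1$. Take $I=\TT$ for sums and $I=[0,1/2]$ for differences. A difference set is symmetric, so in both cases the elements outside $A\pm A$ lie in $2K$ intervals with at most $2\eps N$ elements in total.

Lemma~\ref{lem:patch}, with $k=\lceil\sqrt{\eps N}\rceil$, covers these elements using at most $3\sqrt{\eps N}+2K+1$ more points. The resulting set has size at most $(\sqrt\kappa+O(\sqrt\eps))\sqrt N$ for large $N$, and $\eps$ is arbitrary.
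\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mstd}]
Start with $A+A=\ZZ_N$ and $\abs A\sim\sqrt{2N}$. Alon, Bukh and Sudakov \cite{ABS} proved that every subset of $\ZZ_N$ of size at most $\sqrt N$ is contained in $Y+Y$ for some $Y$ of size $O(\sqrt N\log\log N/\log N)$. Applying this to two halves of $A$, we get $A\subset Y+Y$ with $\abs Y=o(\sqrt N)$.

At most $\abs A^2/4\sim N/2$ residues have four or more representations as differences from $A$. So some $d\notin Y-Y$ has at most three. Destroy them by deleting at most three elements $a_i$ from $A$. The lost sums lie in the sets $a_i+A$. We restore them by adding $Y+t_i$ and $Y+a_i-t_i$, where $t_i$ may be any residue.

Choose the $t_i$ one at a time. The difference $d$ does not occur within a translate of $Y$. It occurs between the two new translates, or between one of them and the current set, for only $O(\abs Y^2+\abs Y\abs A)=o(N)$ values of $t_i$. Avoiding these values, we obtain a set of size at most $\abs A+6\abs Y$ that satisfies \eqref{eq:mstd}.
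\end{proof}

\subsection{Intervals}

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
We handle the three problems together, and call those defining $k_+$ and $k_-$ \emph{restricted}.

\emph{Upper bounds.} Let $f$ be admissible for the relevant constant, and let $\delta>0$. We approximate $f$ in $L^1$ by a step function $\tilde f\ge0$ whose support is compact, and is contained in $(0,1)$ in the restricted cases. Note that
\[
\|f_\pm-\tilde f_\pm\|_1\le\|f-\tilde f\|_1\big(\|f\|_1+\|\tilde f\|_1\big).
\]
If the approximation is good enough, then $\phi=(1+\delta)\tilde f$ satisfies $\int\phi\le(1+2\delta)\int f$, and the set $I_0=\{s\in[0,1]:\phi_\pm(s)\ge1\}$ has measure at least $1-\delta$. Since $\phi_\pm$ is piecewise linear, $I_0$ is a finite union of intervals.

Choose an integer $C\ge8$ such that $\phi$ is supported in $(-C/8,C/8)$. Apply Proposition~\ref{prop:main} to the function $\sqrt C\,\phi(Cx)$ on $[-1/2,1/2)$, with $I=I_0/C$ and with $\eps$ small in terms of $\delta$, $C$ and $\phi$. For large $n$, take $N\equiv1\pmod\xi$ with $Cn\le N<Cn+\xi$. Let $A^*$ be the set of integers in $(-N/2,N/2]$ that are congruent to $\xi a$ for some $a\in A$. By (a),
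\[
\abs{A^*}\le\Big(\int\phi+\delta\Big)\sqrt{\kappa n}.
\]
By (b), we have $A^*\subset(-N/4,N/4)$, and $A^*\subset[0,n]$ in the restricted cases. In particular, an integer in $[0,n]$ that lies in $A^*\pm A^*$ modulo $N$ also lies in $A^*\pm A^*$.

Since $\xi$ is invertible modulo $N$, an uncovered $m\in\{0,\dots,n\}$ either has $m/N\notin I$, or is congruent to $\xi y$ with $y$ in one of the intervals from (c). So the uncovered integers lie in a bounded number of progressions in $\{0,\dots,n\}$ with common difference $\xi$, and these have at most $3\delta n$ terms in total. Lemma~\ref{lem:patch} covers them with $O(\sqrt{\delta n})$ more elements of $\{0,\dots,n\}$. Letting $\delta\to0$ and taking the infimum over $f$ gives the upper bounds.

\emph{Lower bounds.} Let $A$ be an optimal set, so that $\abs A=O(\sqrt n)$. Let $f$ equal $\sqrt{(n+1)/\kappa}$ on the intervals $[\frac a{n+1},\frac{a+1}{n+1})$ for $a\in A$, and $0$ elsewhere. Then
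\[
\int f=\frac{\abs A}{\sqrt{\kappa(n+1)}},
\]
and $f$ is supported in $[0,1]$ in the restricted cases.

The function $f_\pm$ is linear between consecutive multiples of $1/(n+1)$. If $m$ has $\mu(m)$ ordered representations as $a\pm a'$, then $f_+(\frac{m+1}{n+1})=\mu(m)/2$ for sums and $f_-(\frac m{n+1})=\mu(m)$ for differences. For $0\le m\le n$ we have $\mu(m)\ge\kappa$, except possibly for sums of the form $2a$. Thus $f_\pm\ge1$ on $[0,1]$ outside a finite union $E$ of intervals, whose measure is at most $\delta=(2\abs A+1)/(n+1)$.

For small $\gamma>0$, let $E_\gamma$ be the closed $\gamma$-neighborhood of $E$ in $[0,1]$, and put
\[
g(x)=\frac{\sqrt\delta}{\gamma}\mathbf 1_{[0,\gamma]}(x)+\frac{\mathbf 1_{E_\gamma}(x)}{\sqrt\delta}
+\frac{\mathbf 1_{(0,\gamma]}(x)}{\sqrt{\pi x}}+\frac{\mathbf 1_{[1-\gamma,1)}(x)}{\sqrt{\pi(1-x)}} .
\]
The first two terms give $g_+\ge1$ on $E\cap[\gamma,1]$ and $g_-\ge1$ on $E\cap[0,1-\gamma]$. The last two give $g_+\ge1$ on $(0,\gamma)$ and $g_-\ge1$ on $(1-\gamma,1)$. So $f+g$ is admissible. For small enough $\gamma$ we have $\int g\le3\sqrt\delta$, which tends to $0$ as $n\to\infty$. This gives the lower bounds.
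\end{proof}

\section{Discussion and further directions}\label{sec:discussion}

Theorem~\ref{thm:interval} reduces the three interval problems to extremal problems in analysis, but we have not solved those. The two functions behind Corollary~\ref{cor:pi} were chosen for simplicity, and we do not claim that they are optimal. It would be interesting to find $\sigma_+$ and $\sigma_-$, and to decide whether $\sigma_-=\sigma_-^*$.

Our error terms tend to zero very slowly, since the group in Lemma~\ref{lem:lift} has two coordinates for every block. In particular, the construction gives nothing at lengths within reach of computation. Can Theorem~\ref{thm:cyclic} be proved with an error of $O(N^{1/2-c})$ for some $c>0$?

We have treated only cyclic groups, and we expect Theorem~\ref{thm:cyclic} to hold for sums in all finite abelian groups. For $\FF_2^n$ this is a question about the density of linear codes of covering radius two. One can also ask about longer sums: for fixed $h\ge3$, is $\ZZ_N$ the $h$-fold sum set of a set of size $(1+o(1))(h!\,N)^{1/h}$?

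\appendix

\section{Computing the Fourier transform of the quadric}

Here we prove Lemma~\ref{lem:quadric}. Let $a$ be a quadratic nonresidue modulo $q$, and put
\[
Q(v)=v_1^2+v_2^2+v_3^2+av_4^2,\qquad Q^*(u)=u_1^2+u_2^2+u_3^2+a^{-1}u_4^2 .
\]
Write $e_q(x)=e^{2\pi ix/q}$. The fourth power of the quadratic Gauss sum modulo $q$ is $q^2$. Completing the square in each variable therefore gives, for $t\ne0$,
\[
\sum_{v\in\FF_q^4}e_q\big(tQ(v)+u\cdot v\big)=-q^2e_q\big(-Q^*(u)/(4t)\big).
\]
Averaging the left side over all $t\in\FF_q$, we find that
\[
\sum_{v:\,Q(v)=0}e_q(u\cdot v)=
\begin{cases}
q^3-q^2+q&\text{if }u=0,\\
q-q^2&\text{if }u\ne0\text{ and }Q^*(u)=0,\\
q&\text{if }Q^*(u)\ne0 .
\end{cases}
\]

Give mass $1$ to each zero of $Q$, and add a further mass $q^2/2-q$ at the origin. The total mass is $q^3-q^2/2$, and every nontrivial Fourier coefficient is $q^2/2$ or $-q^2/2$. Let $\nu$ be this measure divided by its total mass. It is symmetric and is supported on $q^3-q^2+q$ points. Its nontrivial Fourier coefficients all have square $\omega^2$, so
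\[
\nu*\nu=(1-\omega^2)q^{-4}+\omega^2\mathbf 1_{\{0\}} .
\]
Finally,
\[
\nu(0)=\frac{q^2-2q+2}{q^2(2q-1)},
\]
which lies between $1/(4q)$ and $1/9$ when $q\ge5$. \qed

\end{document}
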